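\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Hy}{{\mathbb H}}

\begin{document}

\title{On sign changes of eigenfunctions along geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every genus $\ge2$ there is a nonempty open set of hyperbolic surfaces with a reflection on which every even or odd eigenfunction of large frequency $\la$ has at least $c\la^{1/4}$ nodal domains. The same holds for the Dirichlet and Neumann eigenfunctions of every compact hyperbolic triangle that generates a reflection group, and for Neumann eigenfunctions of these triangles the exponent improves to $\frac12-\e$. No eigenfunctions are discarded, and neither arithmetic nor quantum unique ergodicity is used.
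\end{abstract}

\maketitle

\section{General results}

Let $e_\la$ be a real $L^2$-normalized eigenfunction on a compact hyperbolic surface, $-\Delta e_\la=\la^2e_\la$, and let $\gamma$ be a periodic geodesic. The periods of $e_\la$ over $\gamma$ are bounded, by work of Good~\cite{Gd}, Hejhal~\cite{He} and Zelditch~\cite{ZK}. Chen and Sogge~\cite{CS} proved that in negative curvature
\begin{equation}\label{period}
\int_\gamma e_\la\,ds\to0,\qquad \la\to\infty,
\end{equation}
and Sogge, Xi and Zhang~\cite{SXZ} obtained the rate $(\log\la)^{-1/2}$. One would like to read \eqref{period} as saying that all eigenfunctions oscillate along $\gamma$, unlike those on the sphere and the torus. However, without a comparable lower bound for $\int_\gamma|e_\la|\,ds$ it does not produce even one sign change.

The question is of particular interest on the fixed set of a reflection. There, as Ghosh, Reznikov and Sarnak~\cite{GRS,GRS2} observed, sign changes force nodal domains. Assuming the Lindel\"of hypothesis, they showed that the number of nodal domains of Hecke--Maass forms grows like a power of $\la$; see also Ki~\cite{Ki}. Zenz~\cite{Zenz} recently obtained $\la^{1/6-\e}$ unconditionally for the even Hecke--Maass cusp forms on the modular surface. For negatively curved surfaces with a reflection, Jung and Zelditch~\cite{JZ} proved that the number of nodal domains tends to infinity along a subsequence of density one, and Zelditch~\cite{ZL} gave a logarithmic rate. Jang and Jung~\cite{JJ} proved growth along the full sequence, with no rate, assuming quantum unique ergodicity. By Lindenstrauss' theorem~\cite{Li}, this covers the Hecke--Maass forms of the $76$ cocompact arithmetic triangle groups. All the results for the full sequence in negative curvature that we know of in the literature use arithmetic or assume quantum unique ergodicity.

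We shall prove a power lower bound for every eigenfunction without either of these. If $u$ is a real Neumann or Dirichlet eigenfunction on a surface $\Omega$ with boundary, let $N(u)$ be the number of points of $\partial\Omega$, other than vertices, at which $u$, respectively its inward normal derivative $\partial_nu$, changes sign.

\begin{theorem}\label{main}
There is an absolute constant $\ell_0>0$ with the following property. Let $\Omega$ be either
\begin{enumerate}
\item[(T)] a compact hyperbolic triangle whose angles are integer submultiples of $\pi$, or
\item[(H)] a compact connected hyperbolic surface with geodesic boundary which can be cut into right-angled hexagons along disjoint geodesic arcs, orthogonal to the boundary, of length at most $\ell_0$.
\end{enumerate}
Then there are $c,\la_0>0$ so that every real Dirichlet or Neumann eigenfunction $u$ on $\Omega$ of frequency $\la\ge\la_0$ satisfies
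$$N(u)\ge c\la^{\frac14}$$
and has at least $c\la^{\frac14}$ nodal domains.
\end{theorem}

By a reflection of a closed oriented surface $M$ we mean an orientation-reversing isometric involution $\sigma$ with fixed points. Even and odd eigenfunctions on $M$ are the Neumann and Dirichlet eigenfunctions of $M/\sigma$. This quotient can always be cut into right-angled hexagons, and the lengths of the cutting arcs can be prescribed freely. Since the restriction of an eigenfunction to the fixed set is that of its even part, we obtain the following.

\begin{corr}
For every genus $\ge2$ and every topological type of reflection, the moduli space of hyperbolic surfaces with such a reflection contains a nonempty open set on which the following holds for large $\la$. Every even or odd eigenfunction has at least $c\la^{1/4}$ nodal domains, and every eigenfunction that does not vanish identically on the fixed geodesics changes sign on them at least $c\la^{1/4}$ times.
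\end{corr}

Curvature matters in Theorem~\ref{main}. On a Euclidean equilateral triangle with barycentric coordinates $s_j$, the Dirichlet eigenfunctions $\sum_j\sin 2\pi ks_j$ have $N=0$. We do not know how to treat all hyperbolic surfaces with a reflection, and we expect that the true order of $N(u)$ is $\la$. In the next section we shall improve the exponent in one case.

The idea of the proof is as follows. A wave that leaves the boundary in the normal direction hits it again with high frequency, and Green's formula equates the two resulting integrals of the boundary data, as in Bogomolny's transfer operator method~\cite{Bo}. The boundary data have no frequencies much above $\la$. A nonnegative function with this property cannot correlate too well with high frequencies, and this contradicts the identity if there are few sign changes. The use of positivity on the Fourier side is due to Jang and Jung~\cite{JJ}. They compare with the Liouville measure, whereas we compare the eigenfunction with itself.

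Let us fix notation. Write $\la^2=\frac14+\tau^2$, and put
$$f=u|_{\partial\Omega}\ \text{ (Neumann)},\qquad f=\tau^{-1}\partial_nu\ \text{ (Dirichlet)},\qquad \|f\|=\int_{\partial\Omega}|f|\,ds .$$
Let $D\subset\Hy$ be the triangle in case (T), and the universal cover of $\Omega$ in case (H). It is convex, and its sides $S_\alpha$ lie on geodesics $m_\alpha$. Its images under the group $W$ generated by the reflections in the $m_\alpha$ tile $\Hy$, and a ball of fixed radius meets boundedly many tiles. By even or odd reflection, $u$ extends to a bounded, real analytic eigenfunction on $\Hy$, and $f$ extends to a periodic analytic function on each $m_\alpha$. It does not vanish identically there, by uniqueness in the Cauchy problem, so $N(u)<\infty$.

For $z\in D$ let $y_\alpha(z)\ge0$ be the distance to $m_\alpha$, let $x_\alpha(z)\in S_\alpha$ be the foot of the perpendicular, and set
$$a_\alpha=(\cosh y_\alpha)^{-\frac12}.$$
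When we work at a point of $\partial D$, its side is called $S_0$, and $\xi_\alpha\in[-1,1]$ is the derivative of $y_\alpha$ along $S_0$. Finally, let $q(0)=1$, and for $\xi\ne0$ let
$$q(\xi)=1-n^{-2},\qquad n=\text{the least integer with } n|\xi|>1.$$

The geometry of $\Omega$ enters only through the following lemma, whose proof we leave to the end of the section.

\begin{lemma}\label{geom}
If $\ell_0$ is small enough, then in both cases:

{\rm(a)} The series $\sum_\alpha a_\alpha$ converges locally uniformly on $D$ to a bounded function, and
\begin{equation}\label{growth}
\int_{\partial D}e^{-d(z,z')/2}|f(z')|\,ds(z')\le C\|f\|,\qquad z\in D.
\end{equation}
In case {\rm(H)}, $D$ is exhausted by finite unions $D_k$ of hexagons for which the integral of $e^{-d(z,\cdot)/2}$ over $\partial D_k\setminus\partial D$ tends to zero.

{\rm(b)} There is a smooth positive function $w$ on $\partial\Omega$ with the following property. Put $c_\alpha=a_\alpha\,w(x_\alpha)$. At every point $p$ of a closed side $S_0$ one can choose two other sides $S_1,S_2$ and a number $0\le t\le\min(c_1,c_2)$, with $t=0$ unless $|\xi_1|+|\xi_2|>1$, so that
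\begin{equation}\label{contract}
Q:=t+(c_1-t)q(\xi_1)+(c_2-t)q(\xi_2)+\sum_{\alpha\ne0,1,2}c_\alpha<w(p).
\end{equation}
\end{lemma}

We begin with a bound for periods over short segments. What matters is that it is relative to the $L^1$ norm of $f$.

\begin{lemma}\label{short}
We have $\sup|u|+\sup|f|\le C\tau^{1/2}\|f\|$. Moreover, if $J$ is a segment of a side and $|J|\le\tau^{-1/2}$, then
\begin{equation}\label{shortperiod}
\Bigl|\int_Jf\,ds\Bigr|\le C\tau^{-\frac14}\|f\|.
\end{equation}
\end{lemma}

\begin{proof}
A fundamental solution of $-\Delta-\frac14-\tau^2$ on $\Hy$ is
$$G(z,z')=\frac1{2\pi}\int_d^\infty\frac{e^{i\tau t}\,dt}{\sqrt{2\cosh t-2\cosh d}},\qquad d=d(z,z').$$
If $t=d+t'$, the radicand is $4\sinh(d+t'/2)\sinh(t'/2)$. Integrating by parts where $t'\ge\tau^{-1}$, we find that $G=\tau^{-1/2}e^{i\tau d}A(d)$, where $|A^{(j)}(d)|\le C_je^{-d/2}$ for $d,\tau\ge1$.

Given $z_0$ and $R\ge2$, let $U_R$ be the union of the tiles that meet the closed ball $B(z_0,R)$. Green's formula expresses $u$ on $B(z_0,1)$ as an integral over $\partial U_R$. In case (H) this is justified by the exhaustion in Lemma~\ref{geom}(a). On $\partial U_R$ one of the two Cauchy data of $u$ vanishes, and the other is a copy of $\pm f$ or $\pm\tau f$. Hence, if $z_0$ and $x$ lie on the same side and $d(x,z_0)\le1$,
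\begin{equation}\label{rep}
f(x)=\tau^{\frac12}\int_{\partial U_R}e^{i\tau d(x,z')}b(x,z')f(z')\,ds(z'),\qquad|\partial_x^jb|\le C_je^{-d(z_0,z')/2}.
\end{equation}
In the same way $|u(z_0)|\le C\tau^{1/2}\int_{\partial U_R}e^{-d(z_0,\cdot)/2}|f|\,ds$ for every $z_0$.

We claim that if $\Sigma$ is a sector at $z_0$ of angle at most $e^{-R}$, then
\begin{equation}\label{sector}
\int_{\partial U_R\cap\Sigma}e^{-d(z_0,z')/2}|f(z')|\,ds(z')\le Ce^{-R/2}\|f\|.
\end{equation}
Fix $z_\Sigma\in\Sigma$ at distance $R$ from $z_0$. A point $z'\in\partial U_R\cap\Sigma$ has $d(z_0,z')\ge R$, and it lies in a tile that contains some $z''\in B(z_0,R)$. The tile contains $[z'',z']$. Since each side of a hyperbolic triangle is within distance $0.9$ of the other two, $[z'',z']$ passes within distance $2$ of the point of $[z_0,z']$ at distance $R$ from $z_0$. Thus the tile is one of the boundedly many that meet $B(z_\Sigma,3)$, and $d(z_0,z')\ge R+d(z_\Sigma,z')-1$. Now \eqref{sector} follows from \eqref{growth}. Taking $R=2$ gives the sup-norm bounds.

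Next let $\chi$ be supported in an interval of length $r\in[\tau^{-1},\tau^{-1/2}]$, with $|\chi^{(j)}|\le C_jr^{-j}$. Take $z_0$ in this interval and $e^R=10\tau r$. Let $\vartheta$ be the angle at $z_0$ between the side and $[z_0,z']$. On the support of $\chi$ we have $|\partial_xd(x,z')|=|\cos\vartheta|+O(r)$, and $r\le(\tau r)^{-1}$. Two integrations by parts therefore give
$$\Bigl|\int\chi(x)e^{i\tau d(x,z')}b(x,z')\,dx\Bigr|\le Cr\,e^{-d(z_0,z')/2}\bigl(1+\tau r|\cos\vartheta|\bigr)^{-2}.$$
The last factor has a bounded sum over a partition into sectors of angle $\approx(\tau r)^{-1}$. So \eqref{rep} and \eqref{sector} yield
$$\Bigl|\int\chi f\,ds\Bigr|\le C\tau^{\frac12}r(\tau r)^{-\frac12}\|f\|=Cr^{\frac12}\|f\|.$$
By a Whitney decomposition, the indicator function of $J$ is a sum of such functions $\chi$, boundedly many for each dyadic $r$, and of a remainder with $L^1$ norm $O(\tau^{-1})$. Summing, and using the bound for $\sup|f|$ on the remainder, we get \eqref{shortperiod}.
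\end{proof}

The next lemma is the identity mentioned above. Let $\sigma_\alpha=1$ in the Dirichlet case and $\sigma_\alpha=\partial_ny_\alpha\in[-1,1]$ in the Neumann case.

\begin{lemma}\label{transport}
Let $g$ be a real function on $\partial\Omega$ that vanishes near the vertices and satisfies $|g|\le C_0$ and $|g'|\le C_0\e^2\tau^{1/2}$. If $\e$ is small and $\tau\ge\e^{-2}$, then
\begin{equation}\label{identity}
\Bigl|\int_{\partial\Omega}f\cdot\Bigl(g+\sum_{\alpha\ne0}\sigma_\alpha a_\alpha\,g(x_\alpha)\cos\tau y_\alpha\Bigr)ds\Bigr|\le C\e\|f\|,
\end{equation}
where $C$ depends only on $\Omega$ and $C_0$.
\end{lemma}

\begin{proof}
In Fermi coordinates about $m_\alpha$ the metric is $dy^2+\cosh^2y\,dx^2$. The function $v=(\cosh y)^{-1/2}V$ solves $-\Delta v=\la^2v$ if and only if
\begin{equation}\label{ode}
V_{yy}+\tau^2V=(\cosh y)^{-2}LV,\qquad L=\tfrac14-\partial_x^2.
\end{equation}
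Put $\Lambda=\e\tau^{1/2}\ge1$. Let $\mathcal B$ be the Banach space of bounded functions of $x$ with spectrum in $[-\Lambda,\Lambda]$, with the sup norm. By Bernstein's inequality, $\partial_x$ and $L$ have norms at most $\Lambda$ and $2\Lambda^2$ on $\mathcal B$. Regard $g$ as a function on $m_\alpha$, zero outside $S_\alpha$. Convolving with an even mollifier gives $\tilde g\in\mathcal B$ with $|\tilde g-g|\le C\Lambda^{-1}\sup|g'|\le C\e$. The integral operator in
$$V(y)=e^{i\tau y}\tilde g+\frac1\tau\int_y^\infty\sin\bigl(\tau(y'-y)\bigr)\,\frac{LV(y')}{\cosh^2y'}\,dy',\qquad y\ge0,$$
has norm at most $2\e^2$ on bounded continuous $\mathcal B$-valued functions. Iteration therefore produces a solution of \eqref{ode} with
$$V=e^{i\tau y}g+O(\e),\qquad(i\tau)^{-1}V_y=e^{i\tau y}g+O(\e),\qquad\tau^{-1}V_x=O(\e).$$
The corresponding solution $v_\alpha$ on $D$ satisfies
$$v_\alpha=a_\alpha\bigl(e^{i\tau y_\alpha}g(x_\alpha)+O(\e)\bigr),\qquad
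\frac{\nabla v_\alpha}{i\tau}=a_\alpha\bigl(e^{i\tau y_\alpha}g(x_\alpha)\nabla y_\alpha+O(\e)\bigr).$$
By Lemma~\ref{geom}(a), $v=\sum_\alpha v_\alpha$ converges locally in $C^1$. It is invariant under deck transformations, so it is a solution on $\Omega$. Green's formula gives $\int_{\partial\Omega}fv\,ds=0$ in the Dirichlet case and $\int_{\partial\Omega}f\,(i\tau)^{-1}\partial_nv\,ds=0$ in the Neumann case. Taking real parts, we obtain \eqref{identity}.
\end{proof}

We now turn to positivity. Call a function $b$, depending on $\tau$, \emph{slowly varying} if $|b^{(j)}|\le C_j\tau^{j/2}$ for all $j\ge0$. Part (i) below is a weak form of the classical bounds for the coefficients of nonnegative trigonometric polynomials~\cite{ES}.

\begin{lemma}\label{positive}
Let $I$ be a compact interval in $m_0$, and let $\phi_1,\phi_2$ be fixed smooth real functions on $I$ with $|\phi_j'|\le1$. Let $\chi,b_1,b_2$ be real and slowly varying, with $\operatorname{supp}\chi\subset I$ and $|b_j|\le1$, and suppose that $F=\chi f\ge0$. Fix a positive integer $n$.

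{\rm(i)} If $n|\phi_1'|>1$ on $I$, then
$$\int Fb_1\cos\tau\phi_1\,ds\le(1-n^{-2})\int F\,ds+O(\tau^{-1})\|f\|.$$

{\rm(ii)} If $|\phi_1'|+|\phi_2'|>1$ on $I$, then
$$\int F(b_1\cos\tau\phi_1+b_2\cos\tau\phi_2)\,ds\le(1+n^{-1})\int F\,ds+O(\tau^{-1})\|f\|.$$
\end{lemma}

\begin{proof}
Let $V_k(y)$ be the coefficient of $e^{ikx}$ in the Fourier series of $(\cosh y)^{1/2}u$ in Fermi coordinates about $m_0$. By \eqref{ode},
$$V_k''=\bigl((k^2+\tfrac14)(\cosh y)^{-2}-\tau^2\bigr)V_k .$$
If $|k|\ge(1+\delta)\tau$, the factor on the right is at least $c_\delta^2k^2$ on an interval $[0,y_\delta]$. Since $V_k(0)$ or $V_k'(0)$ vanishes, comparison with $\sinh c_\delta|k|y$ or $\cosh c_\delta|k|y$ gives, with constants depending on $\delta$,
\begin{equation}\label{band}
|\hat f(k)|\le Ce^{-c|k|}\sup|u|,\qquad|k|\ge(1+\delta)\tau.
\end{equation}
Suppose that $\phi$ is a fixed phase with $|\phi'|\ge1+2\delta$ on $I$, and expand $f$ in its Fourier series. For the frequencies in \eqref{band} we use Lemma~\ref{short}. For the others we use $|\hat f(k)|\le C\|f\|$ and integrate by parts repeatedly, gaining $\tau^{-1/2}$ each time. The result is
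\begin{equation}\label{out}
\int Fe^{i\tau\phi}\,ds=O(\tau^{-1})\|f\|.
\end{equation}

Multiplying $\chi$ by each of the four nonnegative functions $\frac14(1\pm b_1)(1\pm b_2)$, we reduce to the case where $b_1,b_2$ are constants $\pm1$. Then $b_j\cos\tau\phi_j=\cos A_j$, where $A_j$ is $\tau\phi_j$ or $\tau\phi_j+\pi$. Part (i) follows from \eqref{out} and the inequality $1-\cos nA_1\le n^2(1-\cos A_1)$.

In (ii) neither $\phi_j'$ vanishes, so after changing the signs of the $\phi_j$ we may assume that both derivatives are positive. Let $K_n(t)=\sum_{|k|<n}(1-|k|/n)e^{ikt}\ge0$ be Fej\'er's kernel. Then
$$0\le(1-\cos A_1)K_n(A_1+A_2)=1-\cos A_1-(1-n^{-1})\cos A_2+\cdots.$$
The omitted terms have phases $k(A_1+A_2)$ with $k\ne0$, or $A_1+k(A_1+A_2)$ with $k\ne0,-1$. Each of these has derivative at least $\tau(\phi_1'+\phi_2')$ in absolute value, so \eqref{out} applies to it. Integrating against $F$ gives (ii).
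\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first make Lemma~\ref{geom}(b) uniform. By continuity and compactness there are $c_*>0$, an integer $n$, and a finite cover of the sides of $\Omega$ by intervals $I$ with the following property. To each $I$ belong two sides $S_1,S_2$ and constants $\bar c_j\ge t\ge0$ and $q_j$, such that on $I$ we have $c_j\le\bar c_j$ and
\begin{equation}\label{uniform}
(1+n^{-1})t+\sum_{j=1,2}(\bar c_j-t)q_j+\sum_{\alpha\ne0,1,2}c_\alpha\le w-c_*.
\end{equation}
Here $|\xi_1|+|\xi_2|>1$ on $I$ if $t>0$, and either $q_j=1$, or $q_j=1-n_j^{-2}$ with $n_j|\xi_j|>1$ on $I$.

Let $\e$ be small and $\rho=\e^{-2}\tau^{-1/2}$. Let $Z\subset\partial\Omega$ be the set of points within distance $\rho$ of a sign change or a vertex. Take the sign of $f$, replace it by zero within $\rho/2$ of those points, and mollify at scale $\rho/4$. This gives a function $\psi$ which vanishes near the vertices and satisfies
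\begin{equation}\label{psi}
|\psi|\le1,\qquad F:=\psi f\ge0,\qquad\psi^2=1\text{ off }Z,\qquad|\psi^{(j)}|\le C_j\rho^{-j}.
\end{equation}
Apply Lemma~\ref{transport} to $g=w\psi$, and write $f=\psi F+(1-\psi^2)f$ in the terms with $\alpha\ne0$. For large $\tau$ we get
$$\int wF\,ds\le\int F\sum_{\alpha\ne0}c_\alpha\beta_\alpha\cos\tau y_\alpha\,ds+C\e\|f\|+C\int_Z|f|\,ds,$$
where $\beta_\alpha=-\psi\,\sigma_\alpha\,\psi(x_\alpha)$ is slowly varying and $|\beta_\alpha|\le1$.

Now insert a partition of unity subordinate to the intervals $I$. On $I$ put $b_j=c_j\beta_j/\bar c_j$. The terms $\alpha=1,2$ add up to
$$t\,(b_1\cos\tau y_1+b_2\cos\tau y_2)+\sum_{j=1,2}(\bar c_j-t)\,b_j\cos\tau y_j .$$
We estimate the first part by Lemma~\ref{positive}(ii) and the second by Lemma~\ref{positive}(i). If $q_j=1$, and for all other $\alpha$, we use the trivial bound. By \eqref{uniform} we conclude that
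$$c_*\int F\,ds\le\bigl(C\e+O_\e(\tau^{-1})\bigr)\|f\|+C\int_Z|f|\,ds,$$
with $C$ independent of $\e$. Since $\int F\,ds\ge\|f\|-\int_Z|f|\,ds$, we can fix $\e$ so small that
$$\int_Z|f|\,ds\ge c\|f\|$$
for large $\tau$. But $Z$ is a union of $O(N(u)+1)$ intervals of length at most $\tau^{-1/2}$ on each of which $f$ has one sign. So Lemma~\ref{short} gives $\int_Z|f|\,ds\le C(N(u)+1)\tau^{-1/4}\|f\|$, and therefore $N(u)\ge c\tau^{1/4}$.

It remains to count nodal domains, which we do as in \cite{GRS,JZ}. The union of $\partial\Omega$ and the nodal set is a finite graph, once a vertex is placed on each closed curve that has none. All vertices have degree at least $2$, and the sign changes have degree at least $3$. Hence the number of edges exceeds the number of vertices by at least $N(u)/2$. Each face has Euler characteristic at most $1$, so there are at least $N(u)/2+\chi(\Omega)$ faces.
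\end{proof}

\begin{proof}[Proof of Lemma~\ref{geom}]
We use the hyperboloid model. If $\nu_\alpha$ is the inward unit normal to the plane of $m_\alpha$, then $\sinh y_\alpha(p)=\langle p,\nu_\alpha\rangle$ and
$$\nabla y_\alpha=\frac{\nu_\alpha+p\sinh y_\alpha}{\cosh y_\alpha},\qquad x_\alpha=\frac{p-\nu_\alpha\sinh y_\alpha}{\cosh y_\alpha}.$$
Let $g_{\alpha\beta}=-\langle\nu_\alpha,\nu_\beta\rangle$. For $\alpha\ne\beta$ this is the cosine of the angle between the two sides in case (T), and the hyperbolic cosine of their distance in case (H). At $p\in S_0$ put $\zeta_\alpha=-\partial_ny_\alpha$, so that $\xi_\alpha^2+\zeta_\alpha^2=1$. Taking inner products, we get
\begin{gather}
\zeta_\alpha=g_{0\alpha}/\cosh y_\alpha,\label{zeta}\\
\sinh y_\alpha\sinh y_\beta=g_{\alpha\beta}+\cosh y_\alpha\cosh y_\beta\,(\xi_\alpha\xi_\beta+\zeta_\alpha\zeta_\beta),\label{gram}\\
\sinh y_\beta(x_\alpha)=(\sinh y_\beta+g_{\alpha\beta}\sinh y_\alpha)/\cosh y_\alpha.\label{foot}
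\end{gather}

\emph{Case} (T). Part (a) is trivial. Here $0\le g_{\alpha\beta}<1$, so \eqref{zeta} gives $\xi_j\ne0$ and $|\xi_j|\ge\tanh y_j$. Then \eqref{gram} gives $\zeta_1\zeta_2\le2|\xi_1\xi_2|$. If we had $|\xi_1|+|\xi_2|\le1$, then
$$\zeta_1^2\zeta_2^2\ge|\xi_1\xi_2|(1+|\xi_1|)(1+|\xi_2|)>4\xi_1^2\xi_2^2,$$
a contradiction. Thus
\begin{equation}\label{sumfreq}
|\xi_1|+|\xi_2|>1\quad\text{everywhere on the closed side }S_0 .
\end{equation}
Take $w=1$, label the sides so that $a_1\ge a_2$, and let $t=a_2$. We have $a_2<1$, since $p$ cannot lie on all three sides. Hence $Q=a_2+(a_1-a_2)q(\xi_1)<1$.

\emph{Case} (H). Now $g_{\alpha\beta}\ge1$, so $|\xi_\alpha|\le\tanh y_\alpha$. By \eqref{zeta} and \eqref{gram}, $\sinh y_\alpha\sinh y_\beta\ge2-\sinh y_\alpha\sinh y_\beta$, that is,
\begin{equation}\label{disjoint}
\sinh y_\alpha\sinh y_\beta\ge1\quad\text{on }S_0,\qquad\text{for }\alpha,\beta,0\text{ distinct}.
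\end{equation}
The hexagons in $D$ form a trivalent tree, glued along their short sides, which are the lifts of the cutting arcs. Apply \eqref{disjoint} at an endpoint of a short side of a hexagon. It shows that this side is at distance at least
$$L_0=\operatorname{arcsinh}(1/\sinh\ell_0)-2\ell_0$$
from the opposite long side and from the other two short sides. There are $3\cdot2^{k-1}$ hexagons at distance $k$ in the tree from a given hexagon $H$. Each is at distance at least $(k-1)L_0$ from $H$, and each meets one new side $S_\alpha$, which is at distance at least $kL_0$ from $H$. Since $L_0\to\infty$ as $\ell_0\to0$, part (a) follows by summing geometric series.

Let $p$ lie on a long side of $H$, and let $S_1,S_2$ be the other two sides of $D$ that meet $H$, labelled so that $y_1\le y_2$. The same count shows that
\begin{equation}\label{far}
\sum_{\alpha\ne0,1,2}a_\alpha(p)=o(1).
\end{equation}
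Here and below $o(1)$ is uniform as $\ell_0\to0$. For a small constant $B>0$ define, on $S_0$,
$$w=1+B\max_{\beta\ne0}\bigl(\sinh^{-2}y_\beta-1\bigr)_+.$$
By \eqref{foot} and \eqref{disjoint}, $\sinh y_\beta(x_\alpha)\ge\coth y_\alpha>1$ for $\beta\ne0,\alpha$, while $\sinh y_0(x_\alpha)=\zeta_\alpha\sinh y_\alpha$. Therefore
\begin{equation}\label{wfoot}
w(x_\alpha)=1+B\bigl(\zeta_\alpha^{-2}\sinh^{-2}y_\alpha-1\bigr)_+\le1+B\sinh^{-2}y_\alpha .
\end{equation}
In particular the last sum in \eqref{contract} is $o(1)$.

Write $q_1=q(\xi_1)$. We have $q_1\le1-\xi_1^2/(1+|\xi_1|)^2$ and $|\xi_1|\le y_1$, so that $a_1\zeta_1^{-2}q_1\le1-\frac14y_1^2+O(y_1^3)$ for small $y_1$. Fix an absolute constant $y_*\in(0,\frac12]$ with
$$a_1\zeta_1^{-2}q_1\le1-\tfrac15\sinh^2y_1\qquad\text{when }y_1\le y_* .$$
For such $y_1$ we have $w(p)=1-B+B\sinh^{-2}y_1$ and $\sinh y_2\ge1$. So \eqref{wfoot} gives
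\begin{equation}\label{gain}
c_1q_1\le w(p)-(1-B)(1-q_1)-\tfrac B5,\qquad c_2\le(1+B)a_2\le(1+B)2^{-\frac14}.
\end{equation}
Next fix $B\le\frac1{20}$ so that
$$\kappa_*=(\cosh y_*)^{-\frac12}(1+B\sinh^{-2}y_*)<1,$$
and then fix $\eta\in(0,y_*)$ with $2(\sinh\eta)^{1/2}\le B/10$.

By \eqref{disjoint}, $\tanh^2y_1+\tanh^2y_2\ge1$, and by \eqref{zeta}, $|\xi_j|\ge\tanh y_j-\sinh\ell_0$ for $j=1,2$. Hence $|\xi_1|+|\xi_2|>1$ whenever $y_1\ge\eta$, provided that $\ell_0$ is small. There are three ranges to consider.

If $y_1\le\eta$, take $t=0$. By \eqref{disjoint}, $a_2\le(\sinh\eta)^{1/2}$, and so \eqref{gain} gives $Q\le w(p)-B/10+o(1)$.

If $\eta\le y_1\le y_*$, then $c_2<0.9<a_1\le c_1$, and we take $t=c_2$. Since $c_2\le1-B$, \eqref{gain} gives
$$Q=c_1q_1+c_2(1-q_1)+o(1)\le w(p)-B/5+o(1).$$

If $y_1\ge y_*$, take $t=\min(c_1,c_2)$. By \eqref{wfoot}, $Q\le\max(c_1,c_2)+o(1)\le\kappa_*+o(1)$, while $w(p)\ge1$.

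Thus \eqref{contract} holds with a uniform margin when $\ell_0$ is small. It then persists, with a slightly smaller $t$, when $w$ is replaced by a smooth uniform approximation.
\end{proof}

\section{Improved results for triangles}

The exponent $\frac14$ came from discarding intervals of length $\la^{-1/2}$ around the sign changes. For Neumann eigenfunctions of triangles we can work in $L^2$ instead of $L^1$, and then only intervals of about one wavelength have to be discarded.

\begin{theorem}\label{improved}
Let $\Omega$ be as in {\rm(T)} and let $\e>0$. Then every real Neumann eigenfunction $u$ of sufficiently large frequency $\la$ satisfies
$$N(u)\ge\la^{\frac12-\e},$$
and hence has at least $\frac12\la^{\frac12-\e}$ nodal domains.
\end{theorem}

Put $h=\tau^{-1}$. Suppose that the theorem fails, so that for some $0<\delta<\frac14$ there is a sequence of $L^2(\Omega)$-normalized eigenfunctions with $h\to0$ and
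\begin{equation}\label{few}
N(u)\le h^{-\frac12+2\delta}.
\end{equation}
These are also eigenfunctions on a closed hyperbolic surface $M$ that covers $W\backslash\Hy$, and they are $O(h^{-1/2})$ in sup norm. After passing to a subsequence they have a semiclassical measure $\mu$ on $S^*\Hy$, which is invariant under $W$ and under the geodesic flow (see \cite{Zw}).

Let $m$ be one of the three geodesics $m_\alpha$. A geodesic that crosses $m$ in a given direction is determined by the crossing point $x$ and the tangential component $\xi\in(-1,1)$ of its velocity. On such geodesics $\mu=\mu_m\otimes dt$, where the flux $\mu_m$ is a measure on $m\times(-1,1)$. By reflection symmetry, $\mu_m$ does not depend on the direction of crossing. Below, $f=u|_m$, and norms and integrals on $m$ are taken over one period.

We need two facts about $f$. The first is the Rellich identity argument of Christianson, Toth and Zelditch~\cite{CTZ}. The second comes from the kernel estimates behind \eqref{period}. We postpone their proofs.

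\begin{lemma}\label{restrict}
{\rm(a)} If $a(x,\xi)$ is smooth, periodic in $x$, and supported in $|\xi|\le1-c$ for some $c>0$, then
$$\langle a(x,hD)f,f\rangle\to4\int a\,(1-\xi^2)^{-\frac12}\,d\mu_m .$$

{\rm(b)} If $a\in C_0^\infty(-1,1)$ and the sets $Z\subset m$ have measure $o(h^{1/2})$, then $\|a(hD)f\|_{L^2(Z)}\to0$.
\end{lemma}

Define $Z$, $\psi$ and $F=\psi f\ge0$ on $m$ as in \eqref{psi}, but now with $\rho=h^{1-\delta}$. By \eqref{few}, $|Z|=O(h^{1/2+\delta})$. If $a\in C_0^\infty(-1,1)$, Taylor's formula for $\psi$ gives, for every $K$,
$$a(hD)F=\sum_{j<K}\frac{(-ih)^j}{j!}\,\psi^{(j)}\,a^{(j)}(hD)f+O(h^{K\delta-\frac12}).$$
By Lemma~\ref{restrict}(a), the terms with $j\ge1$ are $O(h^\delta)$ in $L^2$. Together with part (b), this shows that
\begin{equation}\label{same}
\bigl\|\,|a(hD)F|-|a(hD)f|\,\bigr\|_{L^2}\to0 .
\end{equation}
Also, by \eqref{band} and \eqref{psi}, for each $c>0$ the part of $F$ with frequencies above $(1+c)/h$ is $O(h^\infty)$.

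Choose an even $\varphi\in C_0^\infty(-1,1)$, nonincreasing on $[0,1)$, with $\varphi\ge0$, $\varphi(0)=1$ and $\hat\varphi\ge0$. A multiple of the convolution square of an even, nonnegative, unimodal bump function will do. For a small fixed $\eta>0$ let
$$F_{\xi_0}=\varphi\bigl((hD-\xi_0)/\eta\bigr)F,\qquad\Phi(\xi)=\varphi(\xi/\eta)^2.$$
Then $F_{\xi_0}(x)$ is the integral of $x'\mapsto e^{i\xi_0(x-x')/h}$ against a positive measure of total mass $F_0(x)$. Consequently $|F_{\xi_0}|=|F_{-\xi_0}|\le F_0$. If $\xi_1,\xi_2>0$ and $\xi_1+\xi_2>1+2\eta$, the exponentials with frequencies $\xi_1$ and $-\xi_2$ have inner product $F_{\xi_1+\xi_2}(x)=O(h^\infty)$ with respect to this measure. Bessel's inequality therefore gives
$$|F_{\xi_1}|^2+|F_{\xi_2}|^2\le F_0^2+O(h^\infty).$$

By \eqref{same}, $F_0$ is bounded in $L^2$. Hence so is each $F_{\xi_0}$, and so is $F$. After passing to a further subsequence, $F$ has a semiclassical measure $\nu$ on $m\times[-1,1]$. By \eqref{same} and Lemma~\ref{restrict}(a),
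\begin{equation}\label{nu}
\nu=4(1-\xi^2)^{-\frac12}\mu_m\qquad\text{on }m\times(-1,1).
\end{equation}
Integrate the two pointwise inequalities against nonnegative functions of $x$, and let $\nu_x$ be the conditional measures of $\nu$ on the fibers. Using first rational $\xi_j$ and then continuity, we find that for almost every $x$ and all $\xi_0,\xi_1,\xi_2$,
\begin{gather}
\int\Phi(\xi-\xi_0)\,d\nu_x\le\int\Phi\,d\nu_x,\label{dom}\\
\int\bigl(\Phi(\xi-\xi_1)+\Phi(\xi-\xi_2)\bigr)d\nu_x\le\int\Phi\,d\nu_x\quad\text{if }|\xi_1|+|\xi_2|>1+2\eta.\label{bessel}
\end{gather}

Next we dispose of the vertices. Let $\mu'$ be what remains of $\mu$ after removing the countably many geodesics that carry positive mass. On $M$ these geodesics are closed. Semiclassical measures on a compact hyperbolic surface have positive entropy, by Anantharaman and Nonnenmacher~\cite{AN}, and so $\mu'\ne0$. Moreover, $\mu'$ gives no mass to the set of geodesics through any one point $z$. Indeed, by Poincar\'e recurrence almost every such geodesic passes through a second point of the orbit $Wz$, and only countably many do so. Thus the flux $\mu_m'$ is obtained from $\mu_m$ by deleting countably many fibers $\{x\}\times(-1,1)$, and \eqref{nu}--\eqref{bessel} remain true for $\mu_m'$ once the same fibers are deleted from $\nu$.

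Write $\mu_j'$ for the flux of $\mu'$ through the side $S_j$, and let
$$E=\sum_{j=0}^2\int_{S_j\times(-1,1)}\Phi(\xi)\,d\mu_j'.$$
Follow a geodesic that enters the triangle at $(x,\xi)$, with $x\in S_j$ and $|\xi|\le\eta$, until it leaves at $(x',\xi')$, with $x'\in S_i$. Almost every such geodesic misses the vertices, and this map preserves the flux. Let $\xi_{ij}$ be the derivative of $y_j$ along $S_i$. By \eqref{zeta} we have $\xi_{ij}(x')=\sin\vartheta$, where $\vartheta$ is the angle between $\nabla y_j$ and the outward normal and $0\le\cos\vartheta\le\kappa_0$. Here $\kappa_0<1$ is the cosine of the smallest angle of $\Omega$.

Let $\beta$ be the angle between the geodesic and $\nabla y_j$. Clairaut's relation says that $\cosh y_j\,|\sin\beta|=|\xi|$ along the geodesic, so $|\beta|\le\arcsin|\xi|$. At the exit point $\xi'=\sin(\vartheta\pm\beta)$. Fixing $\kappa\in(\kappa_0,1)$, we conclude that for small $\eta$
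$$|\xi'-\xi_{ij}(x')|\le|\xi|,\qquad(1-\xi'^2)^{\frac12}\le\kappa .$$
In particular $\Phi(\xi)\le\Phi(\xi'-\xi_{ij}(x'))$. By \eqref{sumfreq}, we can also take $\eta$ so small that the two functions $\xi_{ij}$, $j\ne i$, satisfy the condition in \eqref{bessel} everywhere on $S_i$. Using \eqref{nu} and \eqref{bessel}, we get
\begin{align*}
E&\le\kappa\sum_i\int_{S_i\times(-1,1)}\sum_{j\ne i}\Phi\bigl(\xi-\xi_{ij}(x)\bigr)\,\frac{d\mu_i'}{\sqrt{1-\xi^2}}\\
&\le\kappa\sum_i\int_{S_i\times(-1,1)}\Phi(\xi)\,\frac{d\mu_i'}{\sqrt{1-\xi^2}}\le\frac\kappa{\sqrt{1-\eta^2}}\,E.
\end{align*}
If $\eta$ is small enough, this forces $E=0$. Then \eqref{dom} shows that all three fluxes $\mu_j'$ vanish. Every geodesic crosses a side of some tile, so $\mu'=0$. This contradiction proves Theorem~\ref{improved}, once we have established the lemma.

\begin{proof}[Proof of Lemma~\ref{restrict}]
(a) In Fermi coordinates about $m$ let $V=(\cosh y)^{1/2}u$. By \eqref{ode}, $h^2V_{yy}=-P_yV$, where $P_y=1-(\cosh y)^{-2}h^2L$. Let $A$ be the Weyl quantization in $x$ of a real symbol $a$ as in the statement, and put
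$$\mathcal E(y)=\langle A\,hV_y,hV_y\rangle+\operatorname{Re}\langle AP_yV,V\rangle,$$
the inner products being taken in $x$. Then
$$\mathcal E'(y)=\operatorname{Re}\bigl\langle h^{-1}[P_y,A]V,hV_y\bigr\rangle+\operatorname{Re}\bigl\langle A(\partial_yP_y)V,V\bigr\rangle .$$
Both operators here are bounded and microlocalized to the support of $a$, where geodesics cross $m$ transversally. So $\limsup_{h\to0}\int_0^\sigma|\mathcal E'|\,dy=O(\sigma)$ for small $\sigma$. Averaging $\mathcal E$ over $0<y<\sigma$, we see that every limit point of $\mathcal E(0)$ equals
$$\frac1\sigma\int_{0<y<\sigma}2a\,\Bigl(1-\frac{\xi^2}{\cosh^2y}\Bigr)d\mu+O(\sigma),$$
where $\xi$ is dual to $x$. As $\sigma\to0$ this tends to $4\int a\,(1-\xi^2)^{1/2}d\mu_m$, since there are two directions of crossing. On the other hand $\mathcal E(0)=\operatorname{Re}\langle AP_0f,f\rangle$, by the Neumann condition. Taking $a$ independent of $x$ shows first that $f$ is bounded in $L^2$ microlocally in $|\xi|<1$. Terms of lower order in $h$ are then negligible, and replacing $a$ by $a/(1-\xi^2)$ gives (a).

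(b) We may assume that $Z$ lies in the middle of a segment of $m$ which is short compared with the injectivity radius of $M$. Let $\chi\ge0$ be an even Schwartz function with $\chi(0)=1$ and $\hat\chi$ compactly supported. For $T\ge1$ let $K_T$ be the kernel of $\chi(T(\la-\sqrt{-\Delta}))$ on $M$. The parametrix computations of \cite[\S\S1--2]{CS} show that on our segment
$$K_T(x,x')=T^{-1}k(x-x')+O_T(\la^{\frac12}),\qquad k(x)=\la^{\frac12}\sum_\pm a_\pm(|x|)e^{\pm i\la|x|}.$$
The amplitudes depend only on the distance, as the curvature is constant, and we may take them to vanish for $r\ge1$. Uniformly in $T$, they satisfy $|a_\pm(r)|\le C\la^{1/2}$ for $r\le\la^{-1}$ and $|a_\pm^{(j)}(r)|\le C_jr^{-1/2-j}$ for $r\ge\la^{-1}$. One integration by parts shows that $|\hat k(\xi/h)|\le C$ when $|\xi|\le1-c$.

Let $g$ be supported in $Z$ with $\|g\|_{L^2}=1$, and let $\tilde g=a(hD)^*g$. Up to $O(h^\infty)$, $\tilde g$ is supported in the segment, and $\|\tilde g\|_{L^1}\le C|Z|^{1/2}$. Since $\chi\ge0$ and $\chi(0)=1$, the spectral expansion of $K_T$ gives
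$$|\langle a(hD)f,g\rangle|^2\le C\iint K_T(x,x')\,\overline{\tilde g(x)}\,\tilde g(x')\,dx\,dx'+o(1)\le CT^{-1}+C_T\la^{\frac12}|Z|+o(1).$$
The bound is uniform in $g$. Letting $h\to0$ and then $T\to\infty$ proves (b).
\end{proof}

\end{document}
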